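# Controllability on the group of volume-preserving diffeomorphisms: a finite-order criterion and generic stirring by two flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study which deformations of an incompressible medium can be produced by switching among prescribed divergence-free velocity fields. The first part of the paper gives a necessary and sufficient condition on closed manifolds. Every exact volume-preserving diffeomorphism can be approximated in $C^\infty$ if and only if the system is controllable on pairs of points and on unimodular frames. On surfaces, pairs of points suffice. The second part shows that two generic fields are enough, both on closed manifolds and in arbitrary bounded domains. In particular, they approximate every measure-preserving rearrangement of a domain, in any dimension $d\ge2$.

## 1 Introduction

In [12], Hu recently considered the transport equation
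$$\partial_t\theta+\big(u_1(t)X_1+u_2(t)X_2\big)\cdot\nabla\theta=0 \tag{1.1}$$
in a bounded Lipschitz domain of dimension two or three. Here $X_1,X_2$ are fixed divergence-free fields and the amplitudes $u_1,u_2$ are the controls. She constructed a pair of fields for which switching brings every scalar weakly close to its mean. Mixing is only one of the tasks that a stirring device might perform. The general question is which maps can be approximated by the flow of
$$\dot x=\sum_i u_i(t)X_i(x) \tag{1.2}$$
when the same controls act on all particles at once.

For one particle, controllability is decided by the Rashevsky–Chow theorem and the orbit theorem [15], and it holds for a generic pair of fields [13]. Generic controllability of finitely many particles was proved in [4]; see also [2, 9].

Less is known for a continuum of particles. Agrachev and Caponigro [1] control the diffeomorphism group with controls that also depend on the position. For controls depending on time only, Agrachev and Sarychev [4, 5] gave a sufficient condition, which requires the Lie algebra of the system to approximate every vector field, and they verified it for particular systems. To the best of our knowledge, two problems have remained open:

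- Can controllability of a continuum be decided by conditions of finite order?
- Does it hold for a generic pair of fields?

We answer both questions affirmatively for incompressible flows. On a closed manifold, it is necessary and sufficient to control two particles, and to control one particle together with its deformation gradient. Conditions of this kind yield mixing for random flows [7, 10]. We show that they yield controllability on the whole group. The criterion is a global counterpart of Cartan's classification of primitive Lie algebras [14]. On surfaces it resembles the tensor-square test of quantum control [17].

The proof of the criterion studies the orthogonal projection onto the space of admissible velocities. Commutator bounds in the spirit of Beals [6] show that this projection is a singular integral operator. We then rescale it around a point and identify the limit by its affine invariance. The genericity result uses the fact that brackets of fast oscillations produce slow fields, as in the control of fluids by few modes [3].

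Section 2 contains the statements and some tools. The criterion is proved in Section 3, and the results on generic pairs in Section 4.

## 2 Statement of the problem and results

Let $M$ be a compact connected smooth manifold without boundary, of dimension $d\ge2$, with a volume form $\mu$. Vector fields and diffeomorphisms are smooth and carry the $C^\infty$ topology. The flow of $V$ is denoted by $e^{tV}$. A chart is *unimodular* if $\mu$ is the Lebesgue measure in it. Near a point where a divergence-free field $V$ does not vanish, there is a unimodular chart in which $V=\partial_1$.

For a connected open set $\Omega\subseteq M$, possibly $M$ itself, we use the following notation.

- $\mathcal V(\Omega)$ is the closure of the space of divergence-free fields with compact support in $\Omega$. It is a separable Fréchet space.
- $\mathcal D(\Omega)$ consists of the fields $W$ with $i_W\mu=d\alpha$, where $\alpha$ has compact support in $\Omega$. If $d=2$, we also require $\int\alpha\,\mu=0$.
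- $\mathrm{Diff}_{ex}(\Omega)$ is the set of time-one maps of continuous curves $t\mapsto W_t\in\mathcal D(\Omega)$.

Thus $\mathcal D(M)$ is the space of all exact fields. A bounded domain of $\mathbb R^d$ is regarded as a subset of a large flat torus.

Given $\mathcal F\subset\mathcal V(M)$, let $\mathrm{Lie}(\mathcal F)$ be the Lie algebra it generates. Let $G$ be the group generated by the maps $e^{tX}$ with $X\in\mathcal F$ and $t\in\mathbb R$, and let $\overline G$ be its closure. Each element of $G$ is reached by (1.2) in any prescribed time, with piecewise constant controls and one active field at a time. We consider two conditions:

**(T1)** $G$ is transitive on $M^{(2)}:=\{(x,y)\in M\times M:x\ne y\}$.

**(T2)** $G$ is transitive on the bundle of frames $(x,e_1,\dots,e_d)$ with $\mu(e_1,\dots,e_d)=1$.

Their infinitesimal versions, for a linear space $L$ of divergence-free fields, are:

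**(R1)** for $x\ne y$, the map $V\mapsto(V(x),V(y))$ sends $L$ onto $T_xM\oplus T_yM$.

**(R2)** for every $x$, the map $V\mapsto(V(x),DV(x))$ sends $L$ onto $\mathbb R^d\times\mathfrak{sl}_d$ in a unimodular chart.

**Theorem 2.1.** *The inclusion $\overline G\supset\mathrm{Diff}_{ex}(M)$ holds if and only if* (T1) *and* (T2) *hold. If $d=2$, then* (T1) *alone suffices. In particular, the inclusion holds whenever $\mathrm{Lie}(\mathcal F)$ satisfies* (R1) *and* (R2).

**Theorem 2.2.** *Let $\Omega\subseteq M$ be connected and open. For a residual set of pairs $(X,Y)\in\mathcal V(\Omega)^2$, the closure of $\mathrm{Lie}(X,Y)$ contains $\mathcal D(\Omega)$, and $\overline G\supset\mathrm{Diff}_{ex}(\Omega)$. If $\Omega=M$, the last inclusion holds on an open dense set of pairs.*

**Corollary 2.3.** *Let $\Omega\subset\mathbb R^d$ be bounded, connected and open, and let $(X,Y)$ belong to the residual set of Theorem 2.2.*

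(a) *Every measure-preserving map of $\Omega$ into itself is a limit in measure of elements of $G$.*

(b) *For every compact $\mathcal K\subset L^2(\Omega)$ and $\varepsilon>0$, there is a product $g$ of flows of $X$ and $Y$ with nonnegative times such that*
$$\Big|\int_\Omega(f\circ g^{-1}-\bar f)\,\psi\Big|<\varepsilon\qquad\text{for all } f,\psi\in\mathcal K,$$
*where $\bar f$ is the mean of $f$.*

**Remark 2.4.** Neither (T1) nor (T2) can be dropped in general. Hamiltonian fields on a symplectic manifold with $d\ge4$ satisfy only the first. Lifts of divergence-free fields to a nontrivial connected finite cover satisfy only the second. Exactness is also needed, since $\overline G$ preserves it at the level of velocities when $\mathcal F\subset\mathcal D(M)$. It is automatic if $H^{d-1}(M;\mathbb R)=0$.

In a Lipschitz domain the unit ball of $H^1$ is precompact in $L^2$. Hence part (b) extends the mixing theorem of [12] to generic pairs and to all dimensions. All the other statements use controls of both signs, and we give no bound on the number of switchings.

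We now collect our tools. Let $E$ be the closed linear span of the fields $g_*X$, with $g\in G$ and $X\in\mathcal F$.

**Lemma 2.5.** (a) *$E$ is a $\overline G$-invariant Lie algebra, and the time-one map of every continuous curve in $E$ belongs to $\overline G$.*

(b) *For $j=1,2$, condition* (T$j$) *holds if and only if $E$ satisfies* (R$j$).

(c) *Suppose that $E$ spans every tangent space. Let $Z$ be a closed $\overline G$-invariant space of smooth functions or of smooth vector fields. Then every smooth element of the $L^2$ closure of $Z$ belongs to $Z$.*

*Proof.* (a) Suppose that time-dependent fields are bounded in $C^\infty$ and converge weakly in time. Then their flows converge in $C^\infty$, by the lemmas of Gronwall and Ascoli. In particular, $(e^{V/n}e^{W/n})^n\to e^{V+W}$. The fields whose flows lie in $\overline G$ therefore form a closed linear space, and this space contains $E$. Piecewise constant approximation handles curves in $E$. The space $E$ is $\overline G$-invariant by continuity. Differentiating $(e^{tV})_*W$ shows that it is closed under brackets.

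(b) By the orbit theorem [15], the group generated by complete fields on a connected manifold is transitive exactly when their push-forwards under the group span every tangent space. We apply this on $M^{(2)}$ and on the frame bundle, which are both connected.

(c) Choose $V_1,\dots,V_m\in E$ spanning every tangent space, and put $g_s=e^{s_1V_1}\cdots e^{s_mV_m}$. For small $s$, the map $s\mapsto g_s^{-1}(y)$ is a submersion for every $y$. If $\rho$ is a mollifier with small support, the operator
$$A_\rho=\int\rho(s)\,(g_s)_*\,ds$$
therefore has a smooth kernel. It preserves $Z$, so it maps the $L^2$ closure of $Z$ into $Z$. Finally, $A_\rho w\to w$ in $C^\infty$ for smooth $w$ as $\rho$ tends to the Dirac mass. $\square$

Suppose that a space satisfies (R2). By compactness, so does a finite-dimensional subspace $F$. Fix a finite unimodular atlas. Given a point $x_0$, a small $r>0$ and an affine field $\zeta(z)=b+Az$ with $\operatorname{tr}A=0$, there is $V\in F$ such that
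$$\|V\|\le c(|b|+|A|),\qquad r^{-1}V(x_0+rz)=\zeta(z)+O(r). \tag{2.1}$$
The error is bounded in every $C^k$ on bounded sets of $z$, uniformly in $x_0$. Since $d\geq2$, we also have
$$\text{the vectors }(\zeta(z),\zeta(z'))\text{ span }\mathbb R^{2d}\text{ whenever }z\ne z'. \tag{2.2}$$

Throughout, $c$ is a positive constant that may change at each occurrence. It never depends on the points or on the scale parameters under consideration.

## 3 The controllability criterion

We prove Theorem 2.1. Its last assertion follows from the others, because $\mathrm{Lie}(\mathcal F)\subset E$.

**Necessity.** Assume that $\overline G\supset\mathrm{Diff}_{ex}(M)$. Then $E\neq\{0\}$, and $E$ is invariant under the flows of the fields in $\mathcal D(M)$. These flows act transitively on $M$, so for each $x$ there is $V\in E$ with $V(x)\ne0$. Moreover, $[V,W]\in E$ for all $W\in\mathcal D(M)$.

Take a unimodular chart at $x$ in which $V=\partial_1$. For an affine divergence-free field $\zeta$, write $i_\zeta\mu=d(\partial_1\beta)$ with a polynomial form $\beta$. Define $W$ by $i_W\mu=d(\chi\beta)$, where $\chi$ is a cutoff equal to one near $x$. Then $[V,W]$ equals $\zeta$ near $x$ and has arbitrarily small support. So $E$ satisfies (R1) and (R2), and Lemma 2.5(b) applies.

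For sufficiency, Lemma 2.5(a) reduces the task to proving that $\mathcal D(M)\subset E$.

**The case of surfaces.** Let $d=2$ and assume (T1). We use an irreducibility argument of the type familiar from [16].

Let $Z$ be the space of smooth functions whose Hamiltonian fields belong to $E$. It is closed and $\overline G$-invariant, and it contains the constants. It also contains $\mu(V,W)$ for $V,W\in E$, since this is, up to sign, a Hamiltonian of $[V,W]$. By (R1), some such function is nonconstant.

Let $P$ be the orthogonal projection of $L^2(M)$ onto the closure of $Z$. It commutes with the unitary operators induced by $\overline G$. Its Schwartz kernel is thus annihilated by the fields $(V(x),V(y))$ with $V\in E$. By (R1), the kernel equals a constant $\gamma$ on $M^{(2)}$.

The bounded operator $Qf=Pf-\gamma\int f\mu$ has its kernel on the diagonal. If $A$ is open with null boundary, it follows that
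$$1_AQ1_{M\setminus A}=0=1_{M\setminus A}Q1_A$$
as operators. Hence $Q(1_A)=1_A\,Q(1)$, and $Q(1)$ is a constant because $P(1)=1$. These indicators span a dense subspace, so $Q$ is a multiple of the identity.

Consequently, $P$ is scalar on the functions of mean zero. It fixes a nonzero such function, and it fixes the constants, so $P=I$. Lemma 2.5(c) gives $Z=C^\infty(M)$, as required.

In the rest of this section, $d\ge3$ and $E$ satisfies (R1) and (R2).

**The dimension of $E$ is infinite.** We use recurrence in a projective space, as in [11]. Suppose that $\dim E<\infty$. By (R1), the map $x\mapsto\{W\in E:W(x)=0\}$ embeds $M$ equivariantly into a Grassmannian, and hence into a projective space.

By (R2), some $V\in E$ has a zero $p$ with $DV(p)=\operatorname{diag}(1,-1,0,\dots,0)$. Under the embedding, $e^{tV}$ becomes a linear flow $e^{tL}$. Write $L=L_1+L_2$ with commuting terms, where $L_1$ is semisimple with imaginary spectrum and $L_2$ has real spectrum. For a suitable metric, $e^{tL_1}$ is isometric. It preserves the closed set $\Sigma$ of eigenlines of $L_2$, and every orbit of $e^{tL_2}$ converges to a point of $\Sigma$. So all recurrent points of $e^{tL}$ lie in $\Sigma$.

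Recurrent points are dense in $M$ by Poincaré's theorem. Hence the image of $M$ lies in $\Sigma$, where $e^{tL}=e^{tL_1}$ is isometric. This is impossible, since the points on the stable manifold of $p$ converge to $p$.

**Choice of points and scales.** The embedding $C^{1/2}\subset C^0$ is compact and $\dim E=\infty$. So there are $u_n\in E$ with
$$\|u_n\|_{C^{1/2}}=1,\qquad\|u_n\|_{\infty}\to0.$$
Along a subsequence, we find points $x_n,y_n\to x_0$ in one unimodular chart such that
$$r_n:=|x_n-y_n|\to0,\qquad |u_n(y_n)-u_n(x_n)|\ge c\,r_n^{1/2}.$$
We may also assume that
$$\tilde u_n(z):=r_n^{-1/2}\big(u_n(x_n+r_nz)-u_n(x_n)\big)\to\tilde u(z) \tag{3.1}$$
locally uniformly in $\mathbb R^d$. The limit $\tilde u$ is nonconstant.

Fix a Riemannian metric with volume form $\mu$ that is Euclidean on a coordinate ball $B$ around $x_0$. Let $\mathcal H$ be the closure of $E$ in the space $L^2$ of vector fields. From now on, $P$ is the orthogonal projection onto $\mathcal H$.

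**Commutator estimate.** For $V\in E$, put $D_V=[V,\cdot\,]$ and $U_t=(e^{-tV})_*$. Since $e^{tV}$ preserves $\mu$, a change of variables gives
$$U_{-t}^*=m_tU_t,\qquad m_t=(De^{tV})^TDe^{tV}.$$
The operator $U_t$ preserves $\mathcal H$, and $U_{-t}^*$ preserves $\mathcal H^\perp$. Therefore
$$U_tP-PU_t=-PU_t(I-P)=-P(I-m_t)U_t(I-P).$$
We pair this identity with smooth fields and differentiate at $t=0$. In the sense of distributions, we obtain
$$[D_V,P]=P\,\dot m_0\,(I-P). \tag{3.2}$$
The right-hand side is bounded on $L^2$. Finitely many fields of $E$ span all tangent spaces, so $P$ is bounded on $H^1$.

Let $\mathcal B$ be the algebra generated by $P$ and the smooth endomorphisms of $TM$. By (3.2) and Leibniz's rule, $[D_V,\mathcal B]\subset\mathcal B$. This has two consequences. All iterated commutators
$$[D_{V_1},[\dots[D_{V_k},P]\dots]],\qquad V_i\in E, \tag{3.3}$$
are bounded on $L^2$. Also, by induction on $k$, the elements of $\mathcal B$ are bounded on every $H^k$. In particular, $P$ preserves smoothness.

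**Kernel estimate.** We claim that the Schwartz kernel $K$ of $P$ is smooth off the diagonal, and that
$$|K(x,y)|+\delta\,|\nabla K(x,y)|\le c\,\delta^{-d},\qquad\delta=\operatorname{dist}(x,y). \tag{3.4}$$
The kernel of (3.3) is $T_{V_1}\cdots T_{V_k}K$. Here $T_V$ is the derivative along $(V(x),V(y))$ plus a smooth term of order zero that is linear in $V$.

The kernel of an $L^2$-bounded operator is bounded in $H^{-d}_{loc}$ by a multiple of the operator norm. To see this, expand a test function in a Fourier series in one of its two variables. By (R1), every derivative of $K$ then lies in $H^{-d}_{loc}(M^{(2)})$. So $K$ is smooth off the diagonal.

For small $\delta$, dilate a unimodular chart around $x$ by the factor $1/\delta$. The kernel $\delta^dK$ then represents an operator of bounded norm. The same is true of the kernels of (3.3), for each fixed $k$, when the $V_i$ range over a bounded subset of the space $F$ in (2.1).

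By (2.1) and (2.2), finitely many dilated fields span $\mathbb R^{2d}$ on a neighborhood of fixed size of the dilated pair $(x,y)$. They do so uniformly, and all their derivatives are bounded. Hence every derivative of the dilated kernel is uniformly bounded in $H^{-d}_{loc}$ on that neighborhood. Sobolev's embedding gives (3.4).

**Passage to the limit.** For $\phi\in L^2(\mathbb R^d;\mathbb R^d)$, define
$$(J_n\phi)(x)=r_n^{-d/2}\,\phi\Big(\frac{x-x_n}{r_n}\Big)1_B(x),\qquad P_n=J_n^*PJ_n.$$
The $P_n$ are self-adjoint contractions. Let $\phi\in C_c^\infty$. Since $P$ is bounded on $H^1$, the sequence $P_n\phi$ is bounded in $H^1_{loc}$. By (3.4), for large $R$,
$$\int_{\operatorname{dist}(x,x_n)>Rr_n}|PJ_n\phi|^2\le c_\phi R^{-d}.$$
A diagonal argument and density give a subsequence and a self-adjoint operator $P_\infty$ such that, for every $\phi\in L^2$,
$$P_n\phi\to P_\infty\phi,\qquad\|PJ_n\phi-J_nP_\infty\phi\|_2\to0. \tag{3.5}$$
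It follows that
$$\|P_\infty\phi\|_2^2=\lim\|PJ_n\phi\|_2^2=\langle P_\infty\phi,\phi\rangle.$$
So $P_\infty$ is an orthogonal projection. Its range is
$$\mathcal H_\infty=\{\phi:\operatorname{dist}(J_n\phi,\mathcal H)\to0\}, \tag{3.6}$$
and this space consists of divergence-free fields.

**The limit is not zero.** Since $\tilde u$ is nonconstant, there is $\phi\in C_c^\infty$ with
$$\int\phi=0,\qquad\int\tilde u\cdot\phi\ne0.$$
Put $\phi_n=r_n^{-d/2}J_n\phi$. Let $c_n$ be a field that equals the constant vector $u_n(x_n)$ on $B$, obtained with a fixed cutoff. Then $c_n\to0$ in $C^\infty$, and $|u_n-c_n|\le c\operatorname{dist}(\cdot,x_n)^{1/2}$ on $M$.

As $Pu_n=u_n$, we have
$$\langle u_n-c_n,\phi_n\rangle=\langle u_n-c_n,P\phi_n\rangle+\langle(P-I)c_n,\phi_n\rangle. \tag{3.7}$$
The last term is $O(r_n)$, because $(P-I)c_n$ is bounded in $C^1$ and $\phi$ has mean zero. The zero mean and (3.4) also give
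$$|P\phi_n(x)|\le c\,r_n\operatorname{dist}(x,x_n)^{-d-1}\qquad\text{if }\operatorname{dist}(x,x_n)>Rr_n,$$
for large $R$. This region therefore contributes at most $c\,r_n^{1/2}R^{-1/2}$ to the first term on the right of (3.7).

Divide (3.7) by $r_n^{1/2}$ and use (3.1) and (3.5). We obtain
$$\Big|\int\tilde u\cdot\phi-\int_{|z|<R}\tilde u\cdot P_\infty\phi\Big|\le c\,R^{-1/2}.$$
Letting $R\to\infty$ shows that $P_\infty\ne0$.

**Identification of the limit.** Let $\zeta$ be an affine divergence-free field. Choose $V_n$ as in (2.1), at the point $x_n$ and the scale $r_n$. The dilated flows of $V_n$ converge locally in $C^1$ to the flow of $\zeta$. Thus
$$\|(e^{V_n})_*J_n\phi-J_n(e^\zeta)_*\phi\|_2\to0\qquad\text{for all }\phi\in L^2.$$
The operators $(e^{V_n})_*$ are uniformly bounded and preserve $\mathcal H$. By (3.6), $\mathcal H_\infty$ is invariant under translations and under $SL_d(\mathbb R)$.

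By translation invariance, the complexification of $\mathcal H_\infty$ consists of the fields with $\hat\phi(k)\in N_k$ for almost every $k$. Here $N_k\subset k^\perp\otimes\mathbb C$ is a measurable family of subspaces. Invariance under $A\in SL_d$ means that $N_k=AN_{A^Tk}$ for almost every $k$. By Fubini's theorem, there is $k\ne0$ for which this relation holds for almost every $A$.

Let $S\in SL_d$ satisfy $S^Tk=k$. Choose $A$ so that the relation holds for both $A$ and $SA$. Then $N_k=SN_k$. These matrices $S$ act irreducibly on $k^\perp\otimes\mathbb C$, so $N_k$ is either zero or the whole space. The relation transfers the same alternative to almost every frequency. Since $P_\infty\ne0$, we conclude that
$$\mathcal H_\infty=\{\phi\in L^2(\mathbb R^d;\mathbb R^d):\operatorname{div}\phi=0\}. \tag{3.8}$$

**Conclusion.** Let $\eta$ be a smooth one-form with $\int\eta(V)\mu=0$ for all $V\in E$. For $V,W\in E$, we integrate the identity
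$$d\eta(V,W)=V(\eta(W))-W(\eta(V))-\eta([V,W]).$$
This gives $\int d\eta(V,W)\mu=0$, and by continuity the same holds for $V,W\in\mathcal H$.

Take $V=PJ_n\phi$ and $W=PJ_n\psi$, and put $\omega=d\eta(x_0)$. By (3.5) and (3.8),
$$\int_{\mathbb R^d}\omega(\phi,\psi)\,dz=0\qquad\text{for all divergence-free }\phi,\psi\in L^2.$$
By Plancherel's theorem, $\omega$ vanishes on every hyperplane $k^\perp$. As $d\ge3$, any two vectors lie in such a hyperplane. Hence $d\eta(x_0)=0$.

The space of these forms $\eta$ is $G$-invariant, and $G$ is transitive on $M$. So every such $\eta$ is closed.

Finally, let $W\in\mathcal D(M)$. The field $W-PW$ is smooth and orthogonal to $E$, so the one-form $\eta$ associated with it by the metric is closed. Since $i_W\mu$ is exact,
$$\|W-PW\|_2^2=\int\eta(W)\mu=\int\eta\wedge i_W\mu=0.$$
Thus $W\in\mathcal H$, and Lemma 2.5(c) gives $W\in E$. This proves Theorem 2.1. $\square$

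## 4 Generic pairs of fields

We begin with a local statement.

**Lemma 4.1.** *Let $X\in\mathcal V(\Omega)$, and let $Q\subset\Omega$ be a cube in a unimodular chart in which $X=\partial_1$. For a residual set of $Y\in\mathcal V(\Omega)$, the closure of $\mathrm{Lie}(X,Y)$ contains $\mathcal D(Q)$.*

*Proof.* **Wave packets.** Let $\theta=\xi\cdot x$, where $\xi\in\mathbb R^d$ and $\xi_1=1$. We construct complex divergence-free fields $\Psi=\psi_\lambda e^{i\lambda\theta}$, supported in a fixed compact subset of $Q$, such that
$$\|\psi_\lambda\|_{C^j}\le c_j\lambda\quad\text{for all }j,\qquad i[\Psi,\overline\Psi]\to W\ \text{ in }C^\infty\text{ as }\lambda\to\infty. \tag{4.1}$$
The fields $W$ obtained in this way will span $\mathcal D(Q)$.

Let first $d\ge3$. Write $v\wedge w=v\otimes w-w\otimes v$, and take the divergence of a matrix row by row. Divergence-free fields satisfy $[U,V]=\operatorname{div}(V\wedge U)$. Choose vectors $e,f\perp\xi$ and real functions $a,\chi\in C_c^\infty(Q)$, with $\chi=1$ on the support of $a$. Set
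$$\Psi=\frac{1}{i\lambda|\xi|^2}\operatorname{div}\Big(e^{i\lambda\theta}(\chi e+iaf)\wedge\xi\Big).$$
Then $\psi_\lambda=\chi e+iaf+O(\lambda^{-1})$ in every $C^j$. The exponentials cancel in $\overline\Psi\wedge\Psi$, so (4.1) holds with
$$W=-2\operatorname{div}(a\,e\wedge f).$$
The admissible bivectors $e\wedge f$ include those of all planes that do not contain the first coordinate axis. Hence they span $\Lambda^2\mathbb R^d$, and the fields $W$ span $\mathcal D(Q)$.

For $d=2$, take $\Psi=\lambda^{-1/2}\nabla^\perp(be^{i\lambda\theta})$ with real $b\in C_c^\infty(Q)$. The Poisson bracket satisfies
$$\{be^{i\lambda\theta},be^{-i\lambda\theta}\}=-i\lambda\{b^2,\theta\}.$$
So (4.1) holds with $W=\pm\nabla^\perp\{b^2,\theta\}$. Every test function in $Q$ is a difference of two squares of test functions. Every test function of mean zero has the form $\partial_1a_1+\partial_2a_2$ with $a_1,a_2\in C_c^\infty(Q)$. Varying $b$ and $\xi$, we again span $\mathcal D(Q)$.

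**Extraction of a packet.** Fix one of these fields $W$, a field $Y\in\mathcal V(\Omega)$ and an integer $k$. Put
$$Y_\lambda=Y+\lambda^{-k-2}(\Psi+\overline\Psi).$$
Then $Y_\lambda\to Y$ in $C^k$. Let $N=3k+7$. Choose a polynomial $q$ that vanishes to order $N$ at $0$ and at $-1$, and such that $q-1$ vanishes to order $N$ at $1$. With $D=[X,\cdot\,]$, define
$$\Phi=\lambda^{k+2}\,q\Big(\frac{D}{i\lambda}\Big)Y_\lambda .$$
The real and imaginary parts of $\Phi$ belong to $\mathrm{Lie}(X,Y_\lambda)$.

We have $q(D/i\lambda)Y=O(\lambda^{-N})$ in every $C^j(M)$. In $Q$ we have $D=\partial_1$, and therefore
$$q\Big(\frac D{i\lambda}\Big)\big(\psi e^{\pm i\lambda\theta}\big)=e^{\pm i\lambda\theta}\,q\Big(\pm1+\frac{\partial_1}{i\lambda}\Big)\psi .$$
The choice of $q$ and the bounds in (4.1) give
$$\|\Phi-\Psi\|_{C^{k+1}}\le c\,\lambda^{2k+4-N},\qquad\|\Psi\|_{C^{k+1}}\le c\,\lambda^{k+2}.$$
Hence $[\Phi,\overline\Phi]-[\Psi,\overline\Psi]=O(\lambda^{-1})$ in $C^k$. The real field $i[\Phi,\overline\Phi]$ belongs to $\mathrm{Lie}(X,Y_\lambda)$ and converges to $W$ in $C^k$.

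**Category argument.** For fixed $W$ and $k$, consider the set of those $Y$ for which some element of $\mathrm{Lie}(X,Y)$ is at $C^k$ distance less than $1/k$ from $W$. This set is open, since a finite combination of brackets depends continuously on $Y$. It is dense, by the previous step applied with arbitrarily large $k'\ge k$. We intersect these sets over all $k$ and over a countable dense family of the fields $W$. $\square$

**Proof of Theorem 2.2.** If a connected open set $U$ is covered by connected open subsets $U_j$, then $\mathcal D(U)$ is spanned by the spaces $\mathcal D(U_j)$. This follows by applying a partition of unity to $\alpha$. For $d=2$, one also corrects the mean values with bump functions along chains of overlapping sets.

Fix a countable base of coordinate balls $B$ with $\overline B\subset\Omega$. For $W\in\mathcal D(B)$ and an integer $k$, the set
$$\mathcal O=\{(X,Y):\operatorname{dist}_{C^k}(W,\mathrm{Lie}(X,Y))<1/k\}$$
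is open. If $X$ has no zero in $\overline B$, then $W$ is a finite sum of fields from spaces $\mathcal D(Q)$ as in Lemma 4.1. So $\mathcal O$ is dense in the open set of pairs for which $X$ has no zero in $\overline B$. The same holds with the roles of $X$ and $Y$ exchanged.

Let $W$ range over a countable dense subset of $\mathcal D(B)$. We find that, outside a meager set of pairs, the closure of $\mathrm{Lie}(X,Y)$ contains $\mathcal D(B)$ for every ball $B$ of the base on whose closure $X$ or $Y$ has no zero.

Next, a generic pair has no common zero in $\Omega$. On a compact set $C\subset\Omega$ this condition is open. To prove its density, choose $V_1,\dots,V_m\in\mathcal V(\Omega)$ that span the tangent spaces near $C$. The triples $(x,s,t)$ with $x$ near $C$ and
$$X(x)+\sum s_iV_i(x)=Y(x)+\sum t_iV_i(x)=0$$
form a manifold of dimension $2m-d$. Its projection to the variables $(s,t)\in\mathbb R^{2m}$ is a null set.

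For a generic pair, the balls above therefore cover $\Omega$. Hence the closure of $\mathrm{Lie}(X,Y)$ contains $\mathcal D(\Omega)$. Lemma 2.5(a) then gives $\overline G\supset\mathrm{Diff}_{ex}(\Omega)$.

Let finally $\Omega=M$. For each pair in the residual set, $\mathrm{Lie}(X,Y)$ satisfies (R1) and (R2). Finitely many brackets realize (R2) everywhere, and they do so uniformly for nearby pairs. By (2.1) and (2.2), they also realize (R1) for $0<\operatorname{dist}(x,y)<\delta_0$, with the same $\delta_0$ for all nearby pairs. The remaining points $(x,y)$ form a compact set, on which finitely many further brackets suffice. So (R1) and (R2) hold in a neighborhood of $(X,Y)$, and Theorem 2.1 applies there. $\square$

**Proof of Corollary 2.3.** (a) Let $\Gamma$ be the closure of $G$ among measure-preserving maps, for convergence in measure. It is closed under composition and contains the flows of all fields in $\mathcal D(\Omega)$. We approximate permutations of cubes, as in [8].

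Let $R=R'\times R''$ be a box with closure in $\Omega$, where $R'$ is a rectangle in a coordinate plane. Take its center as the origin. We claim that the half-turn
$$(x',x'')\mapsto(-x',x'')$$
of $R$, extended by the identity, belongs to $\Gamma$.

Choose a norm $n$ on $\mathbb R^2$, smooth away from zero, whose unit disc lies in $R'$ and nearly fills it. By homogeneity, the nonconstant orbits of the Hamiltonian $n^2/2$ have a common period. By symmetry, the flow at half that period is $-I$.

Now use the planar stream function $h(n^2(x')/2)\chi(x'')$. Here $\chi$ is a cutoff equal to one on most of $R''$. The function $h$ is constant near $0$, vanishes from slightly below $1/2$ onwards, and satisfies $h'=1$ on most of $(0,1/2)$. At half the period, the resulting flow equals the half-turn outside a set of arbitrarily small measure. If $d=2$, we make the mean of the stream function zero by adding a bump in the small disc where it is constant. This proves the claim.

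Two adjacent grid cubes are exchanged by the half-turn of their union followed by the half-turns of the two cubes. So $\Gamma$ contains all permutations of any face-connected family of closed grid cubes in $\Omega$. Such families exhaust $\Omega$ as the mesh tends to zero.

Given a measure-preserving map $T$, partition $\Omega$ into finitely many sets $A_i$ of small diameter by means of a coarse grid. On a much finer grid, choose a permutation that sends approximately $A_i\cap T^{-1}A_j$ into $A_j$, for all $i$ and $j$. This is possible because $|T^{-1}A_j|=|A_j|$. These permutations approximate $T$ in measure.

(b) Let $\pi(g)$ be the unitary operator induced on $L^2(\Omega\times\Omega)$ by the diagonal action of $g$. Put
$$\mathcal A=\int_0^1\!\!\int_0^1\pi(e^{sX}e^{tY})\,ds\,dt.$$
By strict convexity, a fixed vector of this contraction is fixed by every operator in the integrand, and hence by $\overline G$. It is then annihilated by the fields $(W(x),W(y))$ with $W\in\mathcal D(\Omega)$. These fields span the tangent spaces off the diagonal, so the fixed vector is constant.

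For $f_0=f-\bar f$, the mean ergodic theorem gives
$$\frac1N\sum_{n=1}^N\big\langle\mathcal A^n(f_0\otimes f_0),\psi\otimes\psi\big\rangle\to0.$$
The left-hand side is an average of
$$\Big(\int_\Omega(f_0\circ g^{-1})\,\psi\Big)^2$$
over products $g$ of flows with nonnegative times. We sum over $f$ and $\psi$ in a finite net of $\mathcal K$. For large $N$, a single such $g$ makes all these integrals small. Since composition with $g^{-1}$ is an isometry of $L^2(\Omega)$, the estimate extends to all of $\mathcal K$. $\square$
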